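\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Af}{\mathfrak{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\edab}{\operatorname{ed}_{\mathrm{ab}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PGL}{PGL}

\title[Klein's resolvent problem]{Klein's resolvent problem with abelian accessory irrationalities}
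\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1884 Klein showed that, after two square roots are adjoined, the general quintic becomes an equation with a single parameter, that of the icosahedron. We prove that five is the last degree in which unnested radicals can achieve this. For $n\ge 6$ the general equation of degree $n$ cannot be reduced to one parameter over any abelian extension of its coefficient field, even if the square root of the discriminant is adjoined first. We also prove that only finitely many non-abelian finite simple groups admit such a reduction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper asks whether the icosahedron has a successor. The group $\Af_5$ acts on $\Pb^1$, and Klein \cite{Klein} proved that every equation with group $\Af_5$ is, after the extraction of a square root, pulled back from the cover $\Pb^1\to\Af_5\backslash\Pb^1$. He called the square root an \emph{accessory irrationality}: it does not lie in the splitting field, but by a theorem of Kronecker it cannot be avoided. We ask whether some curve with $\Af_6$-symmetry can do the same for the sextic. The curve may have any genus, and we allow any number of radicals, of any orders. The answer is no.

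\subsection*{From the quintic to the sextic}
Dolgachev, Farb and Looijenga \cite{DFL} study the genus six curves with $\Af_5$-symmetry, which form the Wiman-Edge pencil, and relate them to Klein's geometry of the icosahedron. Curves with $\Af_6$-symmetry, the Valentiner sextics, appear there as well. Their symmetry group acts on $\Pb^2$ \cite{Wiman}, and this action reduces the general sextic to \emph{two} parameters. Hilbert \cite{Hilbert} conjectured that the sextic cannot be solved by algebraic functions of one variable at all. His conjecture is open, and no degree is known for which such functions are insufficient; see \cite{RS}.

The number of parameters needed without accessory irrationalities is the essential dimension of Buhler and Reichstein \cite{BR}. Farb, Kisin and Wolfson \cite{FKW2} define it relative to a prescribed class of accessory irrationalities. The lower bounds that we know of restrict the \emph{degree} of the irrationality. The fixed point method \cite{RY} and the arithmetic method of \cite{FKW1} require it to be prime to a given $p$. Farb and Wolfson \cite{FW} and Shukla \cite{Shukla} treat irrationalities of bounded degree. For instance, an auxiliary equation of degree at most $5$ does not reduce the general equation of degree $n\ge6$ to one parameter \cite{Shukla}. Arbitrary radicals satisfy neither restriction.

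\subsection*{This paper}
Write $\edab(G)$ for the number of parameters needed for the general equation with group $G$ when all abelian accessory irrationalities are allowed. Klein's theorem says that $\edab(\Af_5)=1$. Our main result, Theorem \ref{thm:sextic}, is that
\[
\edab(\Af_6)=2,\qquad\text{and}\qquad \edab(\Af_n)\ge 2\ \text{ for all } n\ge 6 .
\]
Thus a formula shaped like Klein's (radicals, then algebraic functions of one variable, then further radicals) exists precisely in degrees $n\le 5$; see Corollary \ref{cor:formula}. Our second result, Theorem \ref{thm:simple}, is that \emph{only finitely many non-abelian simple groups $G$ have $\edab(G)=1$}, and that each of them has a nontrivial strongly closed abelian $2$-subgroup.

We do not prove Hilbert's conjecture. The radicals adjoined before the one-variable functions must not be nested, apart from the square root of the discriminant. Nor do we decide whether $\Af_5$ is the only simple group with $\edab(G)=1$.

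The proof has two steps. Suppose that a curve $Y$ with $G$-action provides a reduction, and that $G\ne\Af_5$. A Castelnuovo-de Franchis argument first shows that the part of the Jacobian of $Y$ on which $G$ acts nontrivially has complex multiplication. That part therefore has good reduction at $2$, which forces the $2$-adic analytification of $Y$ to branch like a tree at any $G$-fixed point. We then find a connected set of $2$-adic valuations carrying inertia that no abelian extension can remove. For $G=\Af_6$ this set is too symmetric to fit into a single branch.

Several ingredients have precedents. Wild ramification as a substitute for fixed points is the idea of \cite{FKW1}. P\'al \cite{Pal} used group actions on dual graphs to obstruct solvable points on curves. Our set of valuations is modelled on the complex of $2$-subgroups of Brown and Quillen \cite{Quillen}. Complex multiplication on Albanese varieties of cyclic covers is familiar from \cite{CL}, and the averaging in Proposition \ref{prop:rank} is in the spirit of the Reid-Tai criterion as used in \cite{KL}.

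\subsection*{Section-by-section outline}
Section \ref{sect:reductions} defines $\edab$ and recalls the classical upper bounds. Section \ref{sect:forms} treats holomorphic forms on abelian covers of a rational variety and yields the complex multiplication. Section \ref{sect:curves} turns this into a $2$-adic obstruction. Section \ref{sect:lattices} constructs the valuations to which the obstruction applies. Section \ref{sect:main} proves the main theorems.

\subsection*{Conventions}
The base field is $\C$, and $G$ always denotes a non-abelian finite simple group. A \emph{$G$-curve} is a smooth connected projective curve with a faithful action of $G$. If $G\neq\Af_5$, such a curve has genus at least $2$. For a representation $U$ of $G$ in characteristic zero, $U^\sharp$ is the sum of its nontrivial irreducible subrepresentations. For subgroups $A,B$ of a group, $[A,B]$ is the subgroup generated by the commutators $[a,b]$.

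\section{Reductions to a curve}\label{sect:reductions}

\subsection{Abelian accessory irrationalities}\label{subsect:setup}
Let $V$ be a faithful representation of $G$, and put $L=\C(V)$ and $K=L^G$. For $G=\Af_n$ and $V=\C^n$, the field $K$ is generated by the coefficients of the general polynomial of degree $n$ and the square root of its discriminant, and $L$ is the splitting field.

Let $K'/K$ be a finite abelian extension with group $H$. By Kummer theory, these are exactly the extensions generated by finitely many radicals of elements of $K$. Put $M=LK'$. Since $G$ has no nontrivial abelian quotient, $L\cap K'=K$. Hence
\[
\Gal(M/K)=G\times H,\qquad M^H=L,\qquad M^G=K'.
\]

\begin{definition}
We let $\edab(G)$ be the least transcendence degree of a $G$-stable field $F$, with $\C\subset F\subset M$, on which $G$ acts faithfully. The minimum is taken over all $V$, $K'$ and $F$. If $F$ has transcendence degree one, then $F=\C(Y)$ for a $G$-curve $Y$, and we call $(V,K',Y)$ a \emph{Klein reduction} of $G$.
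\end{definition}

For such a field $F$ we have $M=K'F$, so that $M/K'$ is pulled back from $F/F^G$. As $V$ may have trivial summands, auxiliary indeterminates are allowed.

\begin{lemma}\label{lemma:subgroup}
If $G_0\subset G$ is a non-abelian simple subgroup, then $\edab(G_0)\le\edab(G)$.
\end{lemma}
\begin{proof}
The extension $M^{G_0}/L^{G_0}$ is abelian with group $H$, and its composite with $L$ is $M$. So any field $F$ that serves for $G$ also serves for $G_0$.
\end{proof}

\subsection{The icosahedral line and the Valentiner plane}
The following bounds are classical. We include the short proof.

\begin{proposition}\label{prop:upper}
We have $\edab(\Af_5)=1$, $\edab(\Af_6)\le2$ and $\edab(\PSL_2(7))\le 2$.
\end{proposition}
\begin{proof}
These groups act without fixed points on $\Pb^{d}$, for $d=1,2,2$ respectively. Twisting $\Pb^d$ by $L/K$ gives the Severi-Brauer variety of a central simple algebra of degree $2$ or $3$. Such an algebra is split by a cyclic extension $K'$ (in degree $3$ by Wedderburn's theorem). A $K'$-point of the twist is a point $p\in\Pb^d(M)$ on which the Galois action of $G$ agrees with the projective action. The field of definition of $p$ is $G$-stable and has transcendence degree at most $d$. If $G$ acted trivially on that field, $p$ would be a fixed point. So $G$ acts on it faithfully.
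\end{proof}

\section{Holomorphic forms on an abelian cover}\label{sect:forms}

In this section $G\ne\Af_5$, and $V,K',H,M$ are as in Subsection \ref{subsect:setup}. Choose a smooth projective model $S$ of $M$ on which $G\times H$ acts. Decompose its holomorphic $1$-forms under $H$:
\[
H^0(S,\Omega^1_S)=\textstyle\bigoplus_{\chi}\Omega_\chi .
\]
Each $\Omega_\chi$ is a representation of $G$. We regard $L$ as the function field of $\Pb^N$, where $N=\dim V$. An $H$-invariant rational tensor on $S$ is then a rational tensor on $\Pb^N$.

\subsection{Eigenforms along the branch locus}
Let $D\subset\Pb^N$ be a prime divisor. Choose coordinates $(z,y_2,\dots,y_N)$ at a general point of $D$ such that $D$ is given by $z=0$. At a point above it, the normalization of $\Pb^N$ in $M$ is smooth with coordinates $(w,y_2,\dots,y_N)$, where $w^e=z$. The stabilizer of this point is generated by an element $\sigma\in H$ with $\sigma(w)=\exp(2\pi i/e)\,w$. Define $\alpha_D(\chi)\in[0,1)$ by
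\[
\chi(\sigma)=\exp(2\pi i\,\alpha_D(\chi)).
\]
Modulo $\Z$, this is additive in $\chi$.

\begin{lemma}\label{lemma:local}
Let $\omega\in\Omega_\chi$ and $\alpha=\alpha_D(\chi)$. Near the chosen point, $\omega$ is a section of $\Omega^1_{\Pb^N}$ if $\alpha=0$, and a section of $z^{\alpha}\Omega^1_{\Pb^N}(\log D)$ if $\alpha>0$.
\end{lemma}
\begin{proof}
The rational map from the normalization to $S$ is defined in codimension one. So $\omega=a\,dw/w+\sum_j b_j\,dy_j$, with $a$ and the $b_j$ holomorphic and $a$ divisible by $w$. Since $\omega$ is an eigenform, only powers $w^l$ with $l\equiv e\alpha \pmod e$ occur in $a$ and the $b_j$. This gives the claim for $\alpha>0$. If $\alpha=0$, these coefficients are functions of $(z,y)$, and $a$ is divisible by $z$.
\end{proof}

\begin{lemma}\label{lemma:wedge}
If $\omega\in\Omega_\chi$ and $\eta\in\Omega_{\chi^{-1}}$, then $\omega\wedge\eta=0$.
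\end{lemma}
\begin{proof}
The form $\omega\wedge\eta$ is $H$-invariant, so it is a rational $2$-form on $\Pb^N$. For each $D$, the numbers $\alpha_D(\chi)$ and $\alpha_D(\chi^{-1})$ either both vanish or add up to $1$. In both cases Lemma \ref{lemma:local} shows that $\omega\wedge\eta$ has no pole along $D$, because $z\Omega^2(\log D)\subset\Omega^2$. It is therefore holomorphic on $\Pb^N$, and hence zero.
\end{proof}

\subsection{The rank of an eigenspace}
Let $r(\chi)$ be the dimension over $M$ of the span of $\Omega_\chi^\sharp$ in the space $\Omega^1_{M/\C}$ of rational $1$-forms. The next lemma is an equivariant version of the Castelnuovo-de Franchis argument.

\begin{lemma}\label{lemma:cdf}
If $\Omega_\chi^\sharp\neq0$, then $G$ acts faithfully on a unirational variety of dimension at most $r(\chi)$. In particular $r(\chi)\ge2$.
\end{lemma}
\begin{proof}
Put $U=\Omega^\sharp_\chi$ and $r=r(\chi)$. Choose $\omega_1,\dots,\omega_r\in U$ linearly independent over $M$, and write each $u\in U$ as $u=\sum_i f_i(u)\omega_i$. All these forms belong to the same character of $H$, so $f_i(u)\in M^H=L$. Let $E\subset L$ be the field generated over $\C$ by the $f_i(u)$. It is the smallest field of definition of the kernel of the evaluation map
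\[
U\otimes_\C M\to\Omega^1_{M/\C}.
\]
This map is $G$-equivariant and $G$ acts $\C$-linearly on $U$, so $E$ is $G$-stable.

Holomorphic forms on $S$ are closed, and hence $\sum_i df_i(u)\wedge\omega_i=0$. Wedging with all but one of the $\omega_j$ shows that each $df_i(u)$ lies in the span of $\omega_1,\dots,\omega_r$. So $E$ has transcendence degree at most $r$. Being a subfield of $L$, it is unirational.

If $G$ acts nontrivially on $E$, then it acts faithfully, and we are done. Otherwise $G$ acts $E$-linearly on the $r$-dimensional space $\sum_i E\omega_i$. This space contains $U$, so the action is nontrivial. Then $G$ also has a faithful complex representation of dimension $r$, and we can take this as our variety.

Finally, a unirational curve is rational, and $\Af_5$ is the only non-abelian simple finite subgroup of $\PGL_2(\C)$. So $r\ge2$.
\end{proof}

\begin{corollary}\label{cor:onesided}
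At most one of $\Omega^\sharp_\chi$ and $\Omega^\sharp_{\chi^{-1}}$ is nonzero. If $\chi=\chi^{-1}$, then $\Omega^\sharp_\chi=0$.
\end{corollary}
\begin{proof}
If $0\neq\eta\in\Omega_{\chi^{-1}}$, then by Lemma \ref{lemma:wedge} every form in $\Omega_\chi$ is an $M$-multiple of $\eta$. So $r(\chi)\le1$, and Lemma \ref{lemma:cdf} gives $\Omega_\chi^\sharp=0$.
\end{proof}

\subsection{Complex multiplication}
For a $G$-curve $Y$, let $J^\sharp(Y)$ be the image of the endomorphism $|G|-\sum_{g\in G}g$ of its Jacobian $J(Y)$. Its first rational cohomology is isomorphic to $H^1(Y;\Q)^\sharp$.

\begin{proposition}[{\bf Complex multiplication}]\label{prop:cm}
If $(V,K',Y)$ is a Klein reduction of $G\ne\Af_5$, then $J^\sharp(Y)$ is isogenous to a product of abelian varieties with complex multiplication.
\end{proposition}
\begin{proof}
The algebra $\Q[H]$ is a product of cyclotomic fields, and it acts on $H^1(S;\Q)^\sharp$ by endomorphisms of Hodge structures. Let $B$ be the summand on which it acts through one factor $\Q(\zeta_m)$. The eigenspaces of $\Q(\zeta_m)$ in $B\otimes\C$ have the form
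\begin{equation}\label{eq:hodge}
H^1(S;\C)^\sharp_\psi=\Omega_\psi^\sharp\oplus\overline{\Omega^\sharp_{\psi^{-1}}}.
\end{equation}
By Corollary \ref{cor:onesided}, each is purely of type $(1,0)$ or purely of type $(0,1)$. Consequently every $\Q(\zeta_m)$-line in $B$ is a Hodge substructure. Such a line belongs to an abelian variety of dimension $\tfrac12[\Q(\zeta_m):\Q]$ with complex multiplication by $\Q(\zeta_m)$. So $H^1(S;\Q)^\sharp$ is a direct sum of Hodge structures of CM type. The dominant $G$-map $S\dashrightarrow Y$ embeds $H^1(Y;\Q)^\sharp$ in it.
\end{proof}

The next proposition is needed only for the finiteness assertion in Theorem \ref{thm:simple}.

\begin{proposition}\label{prop:rank}
If $G\ne\Af_5$ has a Klein reduction, then $G$ acts faithfully on a unirational variety of dimension at most $12$.
\end{proposition}
\begin{proof}
The curve $Y$ has genus at least $2$, so its quotient by $G$ has smaller genus. Thus $H^0(Y,\Omega_Y^1)^\sharp\ne0$, and $\Omega_\chi^\sharp\ne0$ for some $\chi$. Let $m$ be the order of $\chi$, and put
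\[
\Phi=\{a\in(\Z/m)^\times:\ \Omega^\sharp_{\chi^a}\neq0\}.
\]
The eigenspaces \eqref{eq:hodge} for $\psi=\chi^a$ all have the same dimension, since these characters are Galois conjugate. By Corollary \ref{cor:onesided}, $\Phi$ therefore contains exactly one element of each pair $\{a,-a\}$. In view of Lemma \ref{lemma:cdf}, it suffices to show that $r(\chi^a)\le12$ for some $a\in\Phi$.

Suppose not. For each $a\in\Phi$, choose a nonzero exterior product $\theta_a$ of $13$ elements of $\Omega^\sharp_{\chi^a}$. The tensor $\tau=\bigotimes_{a\in\Phi}\theta_a^{\otimes m}$ is $H$-invariant, so it is a nonzero rational section of a positive tensor power of $\Omega^{13}_{\Pb^N}$. We claim that it has no poles.

Let $D$ be a prime divisor. If $\alpha_D(\chi)=0$, the claim along $D$ follows from Lemma \ref{lemma:local}. Otherwise $\alpha_D(\chi)$ has some order $d\ge2$ in $\Q/\Z$, and the same lemma shows that the order of $\tau$ along $D$ is at least
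\begin{equation}\label{eq:order}
m\sum_{a\in\Phi}\bigl(13\,\alpha_D(\chi^a)-1\bigr).
\end{equation}
Write $\|x\|$ for the distance from $x$ to $\Z$. We have $\alpha_D(\chi^a)\ge\|a\,\alpha_D(\chi)\|$, and the right side is unchanged by $a\mapsto-a$. Moreover $2\pi\|x\|\ge1-\cos2\pi x$. Ramanujan's formula for the sum of the primitive $d$th roots of unity now gives
\[
\frac1{|\Phi|}\sum_{a\in\Phi}\alpha_D(\chi^a)\ \ge\ \frac1{\varphi(d)}\sum_{u\in(\Z/d)^\times}\Bigl\|\frac ud\Bigr\|\ \ge\ \frac1{2\pi}\Bigl(1-\frac{\mu(d)}{\varphi(d)}\Bigr)\ \ge\ \frac1{4\pi}\ >\ \frac1{13}.
\]
So \eqref{eq:order} is positive, which proves the claim. But the bundle of which $\tau$ is a section restricts to a sum of negative line bundles on every line. Hence $\tau=0$, a contradiction.
\end{proof}

\section{Curves over a $2$-adic field}\label{sect:curves}

\subsection{Absolute values and inertia}
Adjoin to $\Q_2$ an indeterminate of absolute value $\rho$ for each real $\rho>0$, and complete an algebraic closure of the resulting valued field. This gives a complete algebraically closed field $k$ of characteristic zero, with residue characteristic $2$ and $|k^\times|=\R_{>0}$. It has the cardinality of the continuum, so it is isomorphic to $\C$. We fix an isomorphism, and from now on write $k$ for the base field and $\Oc$ for its valuation ring.

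For a finitely generated extension $F/k$, let $F^\an$ be the set of real absolute values on $F$ that extend the one on $k$, with the topology of pointwise convergence. This is a Hausdorff space, and restriction to a subfield is continuous.

Suppose that a finite group acts faithfully on $F$ over $k$. We write $D_x$ for the stabilizer of $x\in F^\an$. The \emph{inertia group} $I_x\triangleleft D_x$ is the kernel of the action of $D_x$ on the residue field of $x$. It is solvable.

We use the following standard facts about the Galois extension $M/K$; see \cite[V \S2 and VI \S8]{Bourbaki}. The restriction map $M^\an\to L^\an$ is surjective, and its fibers are the $H$-orbits. If $x'\in M^\an$ lies over $x\in L^\an$, then the projection $G\times H\to G$ maps $D_{x'}$ onto $D_x$ and $I_{x'}$ onto $I_x$.

\begin{lemma}\label{lemma:components}
Let $\Sigma\subset L^\an$ be compact and connected. Then $H$ acts transitively on the connected components of its preimage $\tilde\Sigma\subset M^\an$.
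\end{lemma}
\begin{proof}
If $f\in M$ satisfies $f^n+a_1f^{n-1}+\dots+a_n=0$ with $a_i\in L$, then $|f|\le\max_i|a_i|^{1/i}$. So $|f|$ is bounded on $\tilde\Sigma$. Thus $\tilde\Sigma$ is a closed subset of a product of compact intervals, and is compact. It follows that the continuous bijection $H\backslash\tilde\Sigma\to\Sigma$ is a homeomorphism.

A nonempty open and closed subset of $\tilde\Sigma$ therefore maps onto $\Sigma$, and so meets every $H$-orbit. Hence there are at most $|H|$ disjoint subsets of this kind. The minimal ones are the components, and each of them meets every $H$-orbit.
\end{proof}

\subsection{The branches at a fixed point}
For a curve $Y$ over $k$, the space $k(Y)^\an$ is the complement of $Y(k)$ in the Berkovich analytification $Y^\an$. We recall what we need of its structure from \cite{Berkovich,BPR,BL}.

The space $Y^\an$ is connected and locally path connected. A semistable model of $Y$ determines a finite graph $\Gamma\subset Y^\an$, its dual graph, whose complement is a disjoint union of open discs. The group $H_1(\Gamma;\Z)$ is naturally the character group of the toric part of the reduction of $J(Y)$.

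If the residue field of $y\in k(Y)^\an$ is larger than that of $k$, then it is the function field of a smooth projective curve $C_y$ in characteristic $2$. In that case $y$ is a vertex of $\Gamma$ for a suitable model, and the tangent directions at $y$ correspond naturally to the closed points of $C_y$.

\begin{proposition}\label{prop:branch}
Let $Y$ be a $G$-curve of genus at least $2$ such that $J^\sharp(Y)$ has good reduction, and let $y_0\in k(Y)^\an$ be fixed by $G$. Then $I_{y_0}=1$, and the stabilizer in $G$ of any nonempty connected subset of $Y^\an\ssm\{y_0\}$ has a normal Sylow $2$-subgroup.
\end{proposition}
\begin{proof}
The group $I_{y_0}$ is solvable and normal in $G$, hence trivial. So $G$ acts faithfully on the residue field of $y_0$, and therefore on the curve $C=C_{y_0}$. The stabilizer of a closed point of $C$ is an extension of a cyclic group of odd order by a $2$-group. In particular, $G$ fixes no tangent direction at $y_0$.

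Choose a $G$-equivariant semistable model such that $y_0$ is a vertex of its graph $\Gamma$. Up to equivariant isogeny, $J(Y)$ is the product of $J^\sharp(Y)$ and an abelian variety with trivial $G$-action. The reduction of $J^\sharp(Y)$ has no toric part. So $G$ acts trivially on $H_1(\Gamma;\Q)$.

We claim that each component of $Y^\an\ssm\{y_0\}$ contains only one tangent direction at $y_0$. Suppose that two distinct directions $b,b'$ lie in the same component. Then $\Gamma$ contains a loop that leaves $y_0$ along $b$, returns along $b'$, and does not meet $y_0$ in between. Recording the coefficients of the half-edges at $y_0$ gives an equivariant map from $H_1(\Gamma;\Q)$ to the vector space spanned by the directions. It sends this loop to $b-b'$. So $G$ fixes $b-b'$, and hence fixes $b$, which is impossible.

The stabilizer of a connected subset of $Y^\an\ssm\{y_0\}$ preserves the component containing it. By the claim, it fixes a closed point of $C$, and so has a normal Sylow $2$-subgroup.
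\end{proof}

\begin{remark}
The Wiman-Edge pencil shows that the hypothesis on $J^\sharp(Y)$ is needed. Each of its two irreducible singular members is a copy of $\Pb^1$ with the twelve icosahedral vertices identified in antipodal pairs \cite{DFL}. These twelve points remain distinct in characteristic $2$. A smooth member sufficiently close to such a curve therefore has a bouquet of six loops as its graph. The central vertex is fixed by $\Af_5$. Each loop has a dihedral stabilizer of order $10$, which has no normal Sylow $2$-subgroup.
\end{remark}

\subsection{Inertia that survives abelian extensions}
An abelian extension can remove central inertia, but it cannot remove commutators. This gives the obstruction that we are after.

\begin{theorem}[{\bf The $2$-adic obstruction}]\label{thm:obstruction}
Let $(V,K',Y)$ be a Klein reduction of $G\neq\Af_5$. Let $\Sigma\subset L^\an$ be a nonempty compact connected set such that $[D_x,I_x]\ne1$ for all $x\in\Sigma$. If a subgroup $A\subset G$ preserves $\Sigma$, then $[A,A]$ has a normal Sylow $2$-subgroup.
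\end{theorem}
\begin{proof}
An abelian variety with complex multiplication is defined over a number field, and has potentially good reduction everywhere \cite[Theorem 6]{ST}. So $J^\sharp(Y)$ has good reduction over $k$, by Proposition \ref{prop:cm}.

We next find a fixed point. The Gauss norm attached to a $G$-stable $\Oc$-lattice in $V$ is a $G$-fixed point $x_0\in L^\an$ (see Subsection \ref{subsect:gauss}). Let $x_0'\in M^\an$ lie over it. The group $D_{x_0'}\subset G\times H$ maps onto $G$. Since $H$ is abelian and $G$ is perfect, its commutator subgroup is $G\times1$. Hence the restriction $y_0$ of $x_0'$ to $k(Y)$ is fixed by $G$, and Proposition \ref{prop:branch} applies to it.

Let $\Sigma'$ be a component of $\tilde\Sigma$. By Lemma \ref{lemma:components}, its stabilizer in $A\times H$ maps onto $A$. Taking commutators, we see that $[A,A]\times1$ preserves $\Sigma'$. So the image $T$ of $\Sigma'$ in $k(Y)^\an$ is connected and is preserved by $[A,A]$.

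Let $x'\in\Sigma'$ have images $x\in\Sigma$ and $y\in T$. The group $[D_{x'},I_{x'}]$ lies in $I_{x'}\cap(G\times1)$, and it maps onto $[D_x,I_x]\neq1$. So some nontrivial element of $G$ fixes $x'$ and acts trivially on its residue field. This element lies in $I_y$. As $I_{y_0}=1$, we conclude that $y\ne y_0$. Thus $T\subset Y^\an\ssm\{y_0\}$, and the theorem follows from Proposition \ref{prop:branch}.
\end{proof}

\section{Inertia on a linear representation}\label{sect:lattices}

We now construct sets $\Sigma$ to which Theorem \ref{thm:obstruction} applies. Fix a faithful representation $V$ of $G$ and a Sylow $2$-subgroup $P\subset G$.

\subsection{Gauss norms}\label{subsect:gauss}
A \emph{lattice} is a finitely generated $\Oc$-submodule $\Lambda\subset V$ that spans $V$. It is free, since $\Oc$ is a valuation ring. For a polynomial $f$ on $V$, put
\[
|f|_\Lambda=\max_{v\in\Lambda}|f(v)|.
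\]
This is the largest absolute value of a coefficient of $f$ in coordinates dual to a basis of $\Lambda$. By Gauss's lemma it extends to a point $x_\Lambda\in L^\an$. The residue field of $x_\Lambda$ is generated by the reductions of these coordinates. So for $g\in G$ and $c\in k$ with $|c|<1$ we have
\begin{equation}\label{eq:inertia}
g\Lambda=\Lambda\ \Longrightarrow\ g\in D_{x_\Lambda},
\qquad
(g-1)\Lambda\subset c\Lambda\ \Longrightarrow\ g\in I_{x_\Lambda}.
\end{equation}

\begin{lemma}\label{lemma:lattice}
There is a $c\in k$ with $0<|c|<1$ and the following property. For every subgroup $R\subset P$ there is an $N_G(R)$-stable lattice $\Lambda_R$ such that $(g-1)\Lambda_R\subset c\Lambda_R$ for all $g\in R$.
\end{lemma}
\begin{proof}
Let $J_R\subset\Z[R]$ be the augmentation ideal. It is nilpotent modulo $2$, because $R$ is a $2$-group. Choose $\nu$ such that $J_R^\nu\subset2\Z[R]$ for all $R\subset P$, and choose $c$ with $|2|\le|c|^\nu<1$. Take a $G$-stable lattice $\Lambda_0$ and put
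\[
\Lambda_R=\sum_{j\ge0}c^{-j}J_R^{\,j}\Lambda_0 .
\]
Since $c^{-\nu}J_R^\nu\Lambda_0\subset\Lambda_0$, the terms with $j\ge\nu$ are redundant. So $\Lambda_R$ is a lattice. It is stable under $N_G(R)$, which normalizes $J_R$, and by construction $J_R\Lambda_R\subset c\Lambda_R$.
\end{proof}

Write $x_R$ for the point of $L^\an$ defined by $\Lambda_R$.

\begin{lemma}\label{lemma:path}
For each $R\subset P$ there is a path $\gamma_R$ in $L^\an$ from $x_R$ to $x_P$, along which $D_x\supset N_P(R)$ and $I_x\supset R$.
\end{lemma}
\begin{proof}
For $s\in[0,1]$, choose $a_s,b_s\in k$ with $|a_s|=1-s$ and $|b_s|=s$. Put $\Lambda(s)=a_s\Lambda_R+b_s\Lambda_P$. This lattice is stable under $N_P(R)$, and $(g-1)\Lambda(s)\subset c\Lambda(s)$ for $g\in R$. So $x_{\Lambda(s)}$ has the required properties, by \eqref{eq:inertia}.

To check continuity, let $(e_i)$ and $(e'_j)$ be bases of $\Lambda_R$ and $\Lambda_P$. For a polynomial $f$, expand
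\[
f\Bigl(\sum_i t_ie_i+\sum_j u_je_j'\Bigr)=\sum_{\lambda,\kappa}f_{\lambda\kappa}\,t^\lambda u^\kappa .
\]
Then $|f|_{\Lambda(s)}=\max_{\lambda,\kappa}|f_{\lambda\kappa}|\,(1-s)^{|\lambda|}s^{|\kappa|}$. This is continuous in $s$, and positive if $f\ne0$.
\end{proof}

\subsection{A connected set with non-central inertia}
Let $\Rc$ be the set of subgroups $R\subset P$ with $C_P(R)\subset R$. Let $A_P\subset G$ be the subgroup generated by the normalizers $N_G(R)$ for $R\in\Rc$. Since $P\in\Rc$, we have $P\subset A_P$.

\begin{proposition}\label{prop:normalizers}
Suppose that $G\neq\Af_5$ has a Klein reduction and that $P$ is not abelian. Then $[A_P,A_P]$ has a normal Sylow $2$-subgroup.
\end{proposition}
\begin{proof}
Use the representation $V$ of the given reduction, and put
\[
\Sigma_0=\bigcup_{R\in\Rc}\gamma_R,\qquad \Sigma=\bigcup_{g\in A_P}g\Sigma_0 .
\]
Both sets are compact. The set $\Sigma_0$ is connected, since every $\gamma_R$ contains $x_P$. If $g\in N_G(R)$ with $R\in\Rc$, then $g$ fixes $x_R$, so $g\Sigma_0$ meets $\Sigma_0$. Such elements generate $A_P$, and hence $\Sigma$ is connected.

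For $R\in\Rc$ we have $[N_P(R),R]\ne1$. If $R=P$, this holds by hypothesis. If $R\ne P$, then $N_P(R)$ properly contains $R$, and so is not contained in $C_P(R)$. By Lemma \ref{lemma:path}, $[D_x,I_x]\neq1$ on $\Sigma_0$, and hence on $\Sigma$. Now apply Theorem \ref{thm:obstruction}.
\end{proof}

\section{Equations and simple groups}\label{sect:main}

\subsection{The general equation of degree at least six}

\begin{theorem}[{\bf No icosahedron for the sextic}]\label{thm:sextic}
We have $\edab(\Af_6)=2$, and $\edab(\Af_n)\ge2$ for every $n\ge6$.
\end{theorem}
\begin{proof}
By Lemma \ref{lemma:subgroup} and Proposition \ref{prop:upper}, it suffices to show that $\Af_6$ has no Klein reduction. Consider the four-groups
\[
R_1=\langle(12)(34),(13)(24)\rangle,\qquad R_2=\langle(12)(34),(12)(56)\rangle .
\]
They generate a Sylow $2$-subgroup $P$, which is dihedral of order $8$, and both belong to $\Rc$. The normalizer of $R_1$ contains the alternating group of $\{1,2,3,4\}$. The normalizer of $R_2$ contains $(135)(246)$. So $A_P$ contains the alternating groups of $\{1,2,3,4\}$ and of $\{3,4,5,6\}$, and these generate $\Af_6$.

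Hence $[A_P,A_P]=\Af_6$, which has no normal Sylow $2$-subgroup. By Proposition \ref{prop:normalizers}, there is no Klein reduction.
\end{proof}

We translate this into a statement about formulas.

\begin{corollary}[{\bf Formulas of Klein's type}]\label{cor:formula}
Let $K$ be the field generated over $\C$ by the coefficients of the general polynomial of degree $n$ and the square root of its discriminant. Enlarge $K$ in three stages:
\begin{enumerate}
\item adjoin finitely many radicals of elements of $K$, obtaining $K'$;
\item adjoin finitely many elements $u_i$, each algebraic over $\C(t_i)$ for some $t_i\in K'$;
\item adjoin finitely many radicals, nested to any depth.
\end{enumerate}
The roots of the polynomial can be reached in this way if and only if $n\le5$.
\end{corollary}
\begin{proof}
For $n\le4$ the third stage suffices. For $n=5$, a Klein reduction gives $M=K'\,\C(Y)$, and $\C(Y)$ is algebraic over $\C(t)$ for any nonconstant $t\in\C(Y)^G\subset K'$.

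Let $n\ge6$ and $G=\Af_n$, and suppose that the roots are reached. Let $\Pi$ be the absolute Galois group of $K'$, and let $\rho:\Pi\to G$ be the surjection defined by $M=LK'$. Let $F_i$ be the Galois closure of $\C(t_i,u_i)$ over $\C(t_i)$, and let $\Pi_i\triangleleft\Pi$ be the subgroup fixing $K'F_i$.

Since the third stage is solvable, $\rho(\bigcap_i\Pi_i)$ is a solvable normal subgroup of $G$, hence trivial. Each $\rho(\Pi_i)$ is either trivial or all of $G$. If all were equal to $G$, then the iterated commutator $[\Pi_1,[\Pi_2,[\dots]]]\subset\bigcap_i\Pi_i$ would map onto $G$. So some $\rho(\Pi_i)$ is trivial, that is, $M\subset K'F_i$.

Restriction identifies $\Gal(K'F_i/K')$ with $\Gal(F_i/F_i\cap K')$. It follows that $F=M\cap F_i$ is Galois over $F_i\cap K'$ with group $G$. This field is algebraic over $\C(t_i)$, so it gives a Klein reduction, contrary to Theorem \ref{thm:sextic}.
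\end{proof}

\subsection{The other simple groups}
A subgroup $Z\subset P$ is \emph{strongly closed} if every $G$-conjugate of an element of $Z$ that lies in $P$ lies in $Z$. We use three published results.

The first is the Alperin-Goldschmidt fusion theorem \cite{Gold1}. It implies that two elements of $P$ that are conjugate in $G$ are conjugate in $A_P$.

The second is Goldschmidt's theorem \cite{Gold2}. Together with the identification of the groups of Ree type, it says that a non-abelian simple group with a nontrivial strongly closed abelian $2$-subgroup is one of
\begin{equation}\label{eq:list}
\PSL_2(2^j),\ \ \mathrm{Sz}(2^{2j+1}),\ \ \PSU_3(2^j),\ \ \PSL_2(q)\ (q\equiv\pm3\bmod 8),\ \ J_1,\ \ {}^2G_2(3^{2j+1}).
\end{equation}

The third is the theorem of Prokhorov and Shramov \cite{PS}, made unconditional by Birkar \cite{Birkar}. For each $d$ there is a constant such that every finite group acting faithfully and birationally on a rationally connected variety of dimension $d$ has a normal abelian subgroup of index at most that constant.

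\begin{theorem}[{\bf Finiteness}]\label{thm:simple}
Up to isomorphism, only finitely many non-abelian finite simple groups $G$ have $\edab(G)=1$. Each of them occurs in the list \eqref{eq:list}.
\end{theorem}
\begin{proof}
The group $\Af_5\cong\PSL_2(4)$ is in the list, so assume that $G\ne\Af_5$. By Proposition \ref{prop:rank}, $G$ acts faithfully on a rationally connected variety of dimension at most $12$. Its only normal abelian subgroup is trivial, so its order is bounded by an absolute constant.

If $P$ is abelian, then $P$ itself is a strongly closed abelian subgroup, and it is nontrivial because $G$ has even order. So assume that $P$ is not abelian. Since $G$ is perfect, the focal subgroup theorem says that $P$ is generated by the elements $g^{-1}g'$ with $g,g'\in P$ conjugate in $G$. Such $g,g'$ are conjugate in $A_P$, so $P\subset[A_P,A_P]$.

By Proposition \ref{prop:normalizers}, $P$ is then the unique Sylow $2$-subgroup of $[A_P,A_P]$. Hence $P$ and its center are normal in $A_P$. By the fusion theorem, the center of $P$ is strongly closed. In both cases Goldschmidt's theorem places $G$ in the list \eqref{eq:list}.
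\end{proof}

\begin{remark}
The group $\PSL_2(7)$ is not in the list \eqref{eq:list}, so $\edab(\PSL_2(7))=2$. Yet Klein reduced equations with this group to one parameter, by intersecting his quartic curve with a line and solving the resulting quartic equation; see \cite{FW}. No abelian extension can replace that auxiliary quartic. The example also shows that Proposition \ref{prop:normalizers} becomes false if solvable accessory irrationalities are allowed. Extending Theorem \ref{thm:sextic} to nested radicals would require an argument that distinguishes $\Af_6$ from $\PSL_2(7)$.
\end{remark}

\end{document}
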